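\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem \ref{thm:CH}}
\newtheorem*{corA}{Corollary \ref{cor:HFT}}
\newtheorem*{thmB}{Theorem \ref{thm:once}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Cart}{\mathrm{Cart}}
\newcommand{\Zig}{\mathrm{Zig}}
\newcommand{\fr}{\mathrm{fr}}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
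\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}

\title{Extended Homotopy Field Theories and the Cobordism Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove the cobordism hypothesis in every dimension, for every tangential structure and every symmetric monoidal $(\infty,n)$-category with duals. In particular, fully extended homotopy field theories with an arbitrary target $X$ are classified by maps from $X$ to a space of homotopy fixed points. The proof uses no Morse theory or Cerf theory. It rests on a new universal property: the once-extended category of $n$-dimensional cobordisms with a nowhere zero vector field is obtained from the ordinary $(n-1)$-dimensional cobordism category by adjoining right adjoints, subject to a Beck--Chevalley condition.
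\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A homotopy field theory (HFT), in the sense of Turaev \cite{Tu}, is a topological field theory of manifolds that carry a map to a fixed space $X$. For $X=K(G,1)$, S\"ozer \cite{So} extended the $2$-dimensional theories down to points and found a presentation of their cobordism bicategory. He used it to verify one case of the cobordism hypothesis, that of oriented theories valued in algebras over an algebraically closed field of characteristic zero. In this paper we prove the hypothesis in general.

\subsection{Main results}
A \emph{tangential structure of rank $n$} is a pair $\theta=(B,V)$, where $B$ is a CW-complex and $V$ is a real vector bundle of rank $n$ over it. Let $\Bord_n^\theta$ be the symmetric monoidal $(\infty,n)$-category of cobordisms with $\theta$-structure. For $\theta=(\mathrm{pt},\R^n)$ we write $\Bord_n^{\fr}$. A symmetric monoidal $(\infty,n)$-category $\cC$ \emph{has duals} if its objects are dualizable and its $j$-morphisms have both adjoints for $0<j<n$. We write $\cC^\simeq$ for the space of objects and $\Map^\otimes$ for spaces of symmetric monoidal functors.

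\begin{thmA}
Let $\cC$ be a symmetric monoidal $(\infty,n)$-category with duals.
\begin{enumerate}
\item Evaluation at the point is an equivalence $\Map^\otimes(\Bord_n^{\fr},\cC)\simeq\cC^\simeq$. Hence $O(n)$ acts on $\cC^\simeq$ by rotating framings.
\item If $\theta=(B,V)$ has rank $n$ and $P$ is the orthonormal frame bundle of $V$, then
\[\Map^\otimes(\Bord_n^\theta,\cC)\simeq\Map_{O(n)}(P,\cC^\simeq).\]
\end{enumerate}
\end{thmA}

\begin{corA}
For any CW-complex $X$, the spaces of fully extended oriented and unoriented $n$-dimensional HFTs with target $X$ and values in $\cC$ are
\[\Map\big(X,(\cC^\simeq)^{hSO(n)}\big)\qquad\text{and}\qquad\Map\big(X,(\cC^\simeq)^{hO(n)}\big).\]
\end{corA}

For $n=2$ and $X=K(G,1)$ these are the $(G\times SO(2))$- and $(G\times O(2))$-structured hypotheses studied in \cite{So}.

The role played in \cite{So} by generators and relations is played here by the next theorem. Let $\theta$ have rank $n-1$, and put $\theta\oplus1=(B,V\oplus\R)$. Let $\cK$ be the $\infty$-category of closed $(n-2)$-manifolds and $(n-1)$-dimensional $\theta$-cobordisms. Let $\cD$ be the $(\infty,2)$-category of $(\theta\oplus1)$-manifolds of dimensions $n-2$, $n-1$ and $n$. Two morphisms of $\cK$ that modify disjoint parts of a manifold commute, and we call the resulting square \emph{distant}.

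\begin{thmB}
Let $\cT$ be a symmetric monoidal $(\infty,2)$-category. A symmetric monoidal functor $\cK\to\cT$ extends to $\cD$ if and only if it sends every morphism to a left adjoint and every distant square to a Beck--Chevalley square. In that case the space of extensions is contractible.
\end{thmB}

The idea of the proof is as follows. On an open manifold, a nowhere zero vector field is as good as a submersion to $\R$, which we regard as time. A region in such a manifold can be approximated by a \emph{stepwise} region, whose slices grow or shrink at finitely many moments. A stepwise region is a zigzag in $\cK$, and a field theory is evaluated on it by using right adjoints for the shrinking steps. To see that the approximation does not matter, we need only prove that certain morphisms are invertible (Lemma \ref{lem:balanced}). All higher coherences then follow from the universal property of a localization. Closed manifolds have no time function, and they are recovered by subdivision (Lemma \ref{lem:short}).

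\subsection{Related works}
The cobordism hypothesis is due to Baez and Dolan \cite{BD}. Lurie \cite{Lu} formulated it as in Theorem \ref{thm:CH} and gave a detailed sketch of a proof, based on generalized Morse functions and Igusa's framed functions (see also \cite{EM2}). Harpaz \cite{Ha} completed the case $n=1$. For $n=2$ and bicategorical targets, see Schommer-Pries \cite{SP1}, Pstr\k{a}gowski \cite{Ps} and \cite{So}. The invertible case is proved in \cite{GMTW,SP2}. Ayala and Francis \cite{AF} derive the hypothesis from a conjecture on factorization homology. Grady and P\'avlov \cite{GP1} propose a proof of a geometric version by a handle filtration, and its foundations are being developed in \cite{GP2}. Current work still treats the hypothesis as sketched, or takes it as an assumption \cite{DS,St}. We claim no priority for the statement of Theorem \ref{thm:CH}. Our contributions are its proof and Theorem \ref{thm:once}.

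Several ingredients come from earlier work. The reduction to a fibration over $\cK$ is a form of Lurie's unfolding \cite[\S3.3]{Lu}. Free adjoints are described by zigzags in \cite{DPP,RR}. We deduce a $2$-categorical universal property from a free fibration as is done for spans in \cite{Ma,CLL}. We use Phillips's theorem as in \cite{GMTW}. The sweep through time imitates Hadwiger's construction of the Euler characteristic.

\medskip\noindent\textbf{Conventions.}
Manifolds are smooth. A simplicial space stands for the $\infty$-category it generates, and a \emph{categorical equivalence} is a map that induces an equivalence of these. An edge of a cobordism category may therefore be called a morphism. For a symmetric monoidal higher category $\cC$ we put $\Omega\cC=\Hom(1,1)$, and $\Omega^{-1}\cC$ denotes the delooping $\mathrm B\cC$. The two formal lemmas that we need are proved in the appendix.

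\section{The $\theta$-cobordism Categories}

\subsection{Families and cuts}
Let $\Cart$ be the category of the manifolds $\R^d$ and smooth maps. Let $F$ be a presheaf on $\Cart$ with values in spaces, simplicial spaces or $\infty$-categories. Its \emph{realization} $|F|$ is the colimit of the $F(S)$. If $F(S)$ consists of families over $S$, then $|F|$ is their moduli space. The \emph{stalks} of $F$ are its germs at the origins of the $\R^d$.

\begin{lemma}\label{lem:stalk}
A map of presheaves that is a categorical equivalence on all stalks induces a categorical equivalence of realizations.
\end{lemma}
\begin{proof}
Constant presheaves of spaces on $\Cart$ are hypercomplete sheaves, so a stalkwise equivalence of presheaves of spaces induces an equivalence of realizations (see \cite{ADH}). Let $L$ be the localization of simplicial spaces at complete Segal spaces. It commutes with filtered colimits. Hence $LF\to LG$ is a stalkwise equivalence in each degree, and $|LF|\to|LG|$ is a levelwise equivalence. Finally, $|F|\to|LF|$ is a colimit of categorical equivalences, and so is $|G|\to|LG|$.
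\end{proof}

A \emph{cut} in a manifold $U$ is a closed subset $A$. Its frontier is $\Fr A=A\setminus\Int A$. The cut is \emph{smooth} if $A=\{\varphi\le0\}$, where $0$ is a regular value of $\varphi$ and of $\varphi|_{\partial U}$. A \emph{chain} is a sequence of cuts $A_0\subset\dots\subset A_q$ whose \emph{core} $A_q\setminus\Int A_0$ is compact. The frontiers are allowed to touch. An isomorphism of chains is a germ, along the cores, of a diffeomorphism preserving all the data. Chains can be glued along a common cut, so they form the nerve of a $(2,1)$-category.

A \emph{$\theta$-structure} on $U$ is a bundle map $TU\to V$. A family over $S$ is a submersion $U\to S$ with fiberwise data and with core proper over $S$. Unless it is evaluated at some $S$, a presheaf of families will stand for its realization.

\subsection{The category $\Bord_n^\theta$}
A cell of degree $(k_1,\dots,k_n)$ is an $n$-dimensional $\theta$-manifold with $n$ nested sequences of smooth cuts, the $i$-th of length $k_i$. Frontiers from different sequences are mutually transverse, and the intersection of the $n$ cores is compact. Near the frontier of any cut, the cuts of each later sequence coincide. The moduli spaces of cells form an $n$-fold Segal space, and labelling the components of the core gives the $\Gamma$-structure of disjoint union. Its completion is $\Bord_n^\theta$. This description by cuts is that of \cite{GP2}.

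We use the following standard facts about such moduli spaces \cite{Lu,CS,GMTW}.
\begin{enumerate}
\item[(M1)] Thickening the cuts by small, strictly increasing amounts deforms a compact family of chains into strictly nested ones. This also applies to cuts indexed by a finite poset. By Ehresmann's theorem, each moduli space is therefore a disjoint union, over diffeomorphism types $W$ of cut manifolds, of homotopy quotients of the space of structures on $W$ by $\mathrm{Diff}(W)$.
\item[(M2)] By isotopy extension, restriction to a piece of a strictly nested configuration is a fibration. So moduli spaces of manifolds glued from pieces are homotopy fiber products.
\item[(M3)] Up to levelwise equivalence, the last sequence of cuts may be given by a proper function $f\colon U\to\R$ and regular values $r_0\le\dots\le r_q$, as in \cite{Lu,CS}. The faces in the other directions are then cylinders on which $f$ is a submersion. By jet transversality we may require $f$ to be nonconstant on each component of $U$.
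\item[(M4)] $\Bord_n^\theta$ has duals. For a $j$-morphism $Y$ with $j<n$, the units and counits are cylinders $Y\times I$ with their corners bent. Structures extend over them from one end, and the triangle composites are again cylinders.
\end{enumerate}

\subsection{Cobordisms with boundary}
Until the end of Section \ref{sec:class}, let $n\ge1$ and let $\theta$ have rank $n-1$. Multiplication by $\R$ gives a symmetric monoidal functor $\iota\colon\Bord_{n-1}^\theta\to\Bord_n^{\theta\oplus1}$. Put
\[\cK=\Omega^{n-2}\Bord_{n-1}^\theta,\qquad \cD=\Omega^{n-2}\Bord_n^{\theta\oplus1}.\]
Thus $\cK(S)$ is the category of chains of smooth cuts in families of $\theta$-manifolds without boundary.

Let $\cO(S)$ be the category of chains of smooth cuts in families of $(\theta\oplus1)$-manifolds $U$ with boundary. Along $\partial U$ the structure must consist of a $\theta$-structure on $\partial U$ and an inward vector. Restriction to $\partial U$ is a functor $\partial\colon\cO\to\cK$. An object of $\cO$ is a compact $(n-1)$-manifold $Y$, lying over $\partial Y$. A morphism $Y\to Y'$ is an $n$-manifold $W$ with boundary $Y\cup T\cup Y'$, lying over the cobordism $T$.

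\begin{lemma}\label{lem:O}
The functor $\partial$ is the cocartesian fibration classified by $N\mapsto\Hom_\cD(\emptyset,\iota N)$. A morphism $W$ is cocartesian if it is a collar from $Y\cup T$ to $Y'$. It is cartesian if it is a collar from $Y$ to $T\cup Y'$.
\end{lemma}
\begin{proof}
For each $S$, gluing makes $N\mapsto\Hom(\emptyset,\iota N)$ a pseudofunctor on $\cK(S)$. Let $\cO'(S)$ be its Grothendieck construction, whose morphisms are pairs $(T,W\colon\iota T\circ Y\Rightarrow Y')$. By (M2), the levelwise realization of $\cO'$ is a Segal space with fiber $\Hom_\cD(\emptyset,\iota N)$ over $N$. The edges with $W$ an identity are cocartesian, and transport along them is the gluing action. So $\cO'$ is the stated fibration.

The simplices of $\cO'$ and $\cO$ differ only in the angle at which the frontiers leave $T$. In $\cO'$ this angle is $\pi$, and in $\cO$ it lies in $(0,\pi)$. Allowing all angles in $(0,\pi]$ gives a third simplicial space over $\cK$, into which both include by levelwise equivalences.

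For the last two assertions, consider the spaces of morphisms lying over given morphisms of $\cK$. They are moduli spaces of $n$-manifolds with prescribed boundary. Precomposition with $W$ in the first case, and postcomposition in the second, attaches a collar to part of this boundary. That is an equivalence.
\end{proof}

\subsection{Short cobordisms and time functions}
Call a simplex \emph{short} if its core contains no connected component of the ambient manifold $U$. For $\cO$, this says that every component of the core meets the first or the last frontier. Faces of short simplices are short.

\begin{lemma}\label{lem:short}
Let $\cX$ be $\cO$, or the simplicial space obtained from the $\Gamma$-object $\Bord_n$, for any structure, by fixing all indices but the last simplicial one. Let $\cX'\subset\cX$ be a simplicial subspace that is a union of components in each degree. Suppose that $\cX'$ contains all short simplices, and that it contains a simplex whenever it contains the edge from its first to its last vertex. Then $\cX'\to\cX$ is a categorical equivalence.
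\end{lemma}
\begin{proof}
Use the model (M3). A stalk of $\cX$ is a colimit of nerves $NP$, indexed by the groupoid of germs of families $(U,f)$. Here $P$ is the poset of germs of functions $r$ on $S$ whose value at the origin is regular. Let $N'P$ be the part belonging to $\cX'$. By Lemma \ref{lem:stalk}, it suffices to show that $N'P\subset NP$ is a categorical equivalence.

Regular values are dense. Since $f$ is proper and nonconstant on components, all sufficiently thin slabs over a given compact interval are short. Hence $P$ is a filtered union of finite subposets $Q$ of the following kind. There are $z_0<\dots<z_k$ in $Q$, comparable with all elements of $Q$, such that $z_0$ is least, $z_k$ is greatest, and each edge $z_i<z_{i+1}$ is short.

Let $K\subset N'Q$ be the union of the nerves of the intervals $[z_i,z_{i+1}]$. For a nondegenerate simplex $\sigma$ outside $K$, let $z(\sigma)$ be the least $z_i$ strictly between its end points. Order the simplices $\sigma$ that contain $z(\sigma)$ by the size of the interval they span, and then by dimension. In this order they can be attached along the inner horn at $z(\sigma)$. So $K\subset NQ$ and $K\subset N'Q$ are both inner anodyne.
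\end{proof}

\begin{definition}
A \emph{timed manifold} is an $n$-manifold $U$ with a submersion $t\colon U\to(-\infty,0]$ such that $\partial U=t^{-1}(0)$, a vector field $\partial_t$ with $dt(\partial_t)=1$, and a $\theta$-structure on $\ker dt$. We give it the $(\theta\oplus1)$-structure with last vector $-\partial_t$. Its \emph{slices} are the $\theta$-manifolds $U_s=t^{-1}(s)$. Let $\cJ(S)$ be the category of chains of smooth cuts in families of timed manifolds.
\end{definition}

We use Phillips's theorem in its relative form \cite{Ph}, \cite[Ch.~7]{EM1}. Let $C$ be a codimension zero submanifold, closed in a manifold $M$, such that no component of $M\setminus C$ is relatively compact. Fix a submersion $g$ from a neighborhood of $C$ to an open interval. Then the differential is a weak equivalence from the space of submersions of $M$ to this interval that extend $g$, to the space of nowhere zero $1$-forms that extend $dg$.

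\begin{prop}\label{prop:phillips}
The functor $\cJ\to\cO$ is an equivalence.
\end{prop}
\begin{proof}
A $(\theta\oplus1)$-structure consists of a nowhere zero $1$-form $\alpha$, a vector field on which $\alpha=1$, and a $\theta$-structure on $\ker\alpha$. By (M1), $\cJ_q\to\cO_q$ is therefore obtained by base change from the map $t\mapsto-dt$.

If a simplex is not short, it has no time function, because $t$ would have a minimum. If it is short, take for $U$ the core with open collars attached along the frontiers. Apply Phillips's theorem to the interior of $U$, relative to a collar of $\partial U$. Near $\partial U$, the germs of $t$ and the germs of $\alpha$ both form convex spaces. So $\cJ$ is levelwise equivalent to the subspace of short simplices, and Lemma \ref{lem:short} applies.
\end{proof}

\section{The Stepwise Decompositions}

\subsection{Distant squares and zigzags}
Let $a\subset b\subset d$ be a chain of smooth cuts in a $\theta$-manifold such that $b\setminus a$ and $d\setminus b$ have disjoint closures. Then $c=a\cup(d\setminus b)$ is a smooth cut. A square in $\cK$ is \emph{distant} if it is equivalent to the square formed by such $a,b,c,d$.

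\begin{definition}
A functor $F$ from $\cK$ to an $(\infty,2)$-category is \emph{good} if it sends every morphism to a left adjoint, and for every distant square the mate
\[F(a\subset c)\circ F(a\subset b)^R\longrightarrow F(c\subset d)^R\circ F(b\subset d)\]
is invertible. A \emph{good fibration} $E\to\cK$ is a cocartesian fibration classified by a good functor to $\Cat_\infty$.
\end{definition}

A good fibration is also a cartesian fibration. The condition on mates reads as follows.
\begin{enumerate}
\item[(BC)] A cartesian edge over $a\subset b$ followed by a cocartesian edge over $b\subset d$ can be rewritten as a cocartesian edge over $a\subset c$ followed by a cartesian edge over $c\subset d$.
\end{enumerate}
Let $\Map^{\mathrm{bi}}_\cK$ denote the space of functors over $\cK$ that preserve both kinds of edges. This section proves the following.

\begin{theorem}[Stepwise decomposition theorem]\label{thm:dec}
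For every good fibration $E$, evaluation at the empty manifold is an equivalence $\Map^{\mathrm{bi}}_\cK(\cO,E)\simeq E_\emptyset^\simeq$.
\end{theorem}

Fix disjoint dense sets $\mathbb T_+,\mathbb T_-\subset(-\infty,0)$ of \emph{forward} and \emph{backward} times. Let $J=\{s_1<\dots<s_k\}$ be a subset of their union. Let $[J]$ be the poset on $\{0,\dots,k\}$ generated by $i-1\to i$ for $s_i\in\mathbb T_+$ and by $i\to i-1$ for $s_i\in\mathbb T_-$. Let $\Zig_J$ be the $\infty$-category of functors $z\colon[J]\to\cK$ with $z(0)=\emptyset$. Inserting identities, we form the filtered colimit $\Zig$ of the $\Zig_J$. It maps to $\cK$ by $z\mapsto z(k)$.

The \emph{truncation} $z^\flat$ of $z\in\Zig_J$ is obtained by replacing the last arrow with the identity of $z(k-1)$. There is a \emph{truncation morphism} $z^\flat\to z$ if $s_k$ is forward, and $z\to z^\flat$ if $s_k$ is backward. A functor $\Zig\to E$ over $\cK$ is \emph{admissible} if it sends the former to cocartesian edges and the latter to cartesian edges, for all $J$.

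\begin{lemma}\label{lem:adm}
Evaluation at the empty zigzag is an equivalence from the space of admissible functors to $E_\emptyset^\simeq$.
\end{lemma}
\begin{proof}
The subcategory $\Zig_{J\setminus s_k}\subset\Zig_J$ is full. The truncation morphisms are a coreflection onto it if $s_k$ is forward, and a reflection if $s_k$ is backward. The condition on them thus says that the functor is a relative left or right Kan extension. These exist and are unique \cite[4.3.2.15]{HTT}. By induction on $k$ the lemma holds for $\Zig_J$. Now take the limit over $J$.
\end{proof}

Explicitly, fix $e\in E_\emptyset$. A zigzag has a unique lift starting at $e$ whose forward arrows are cocartesian and whose backward arrows are cartesian. The admissible functor returns its last vertex. A morphism of zigzags is a ladder. It lifts uniquely, starting at $\mathrm{id}_e$, and the functor returns the last rung.

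\subsection{Stepwise cuts}
\begin{definition}
A cut $A$ in a timed manifold is \emph{$J$-stepwise} if the following hold.
\begin{enumerate}
\item Let $I$ be a closed interval between consecutive elements of $J\cup\{-\infty,0\}$. The closure of $A\cap t^{-1}(\Int I)$ is a smooth cut of $t^{-1}(I)$, and $t$ is a submersion on its frontier. We call this frontier a \emph{wall}. The cut $A$ is the union of these closures.
\item At $s\in J$, the two one-sided slices satisfy $A_{s-}\subset A_{s+}$ if $s$ is forward, and $A_{s-}\supset A_{s+}$ if $s$ is backward. This inclusion is the \emph{jump} at $s$.
\end{enumerate}
Let $\cZ_J(S)$ be the category of chains of $J$-stepwise cuts in families over $S$, and let $\cZ=\bigcup_J\cZ_J$.
\end{definition}

\begin{lemma}\label{lem:zig}
There is an equivalence $\cZ\simeq\Zig$ over $\cK$.
\end{lemma}
\begin{proof}
Let $F_J(S)$ be the category of functors $[J]\to\cK(S)$ starting at $\emptyset$. Multiplying each vertex by its time interval and gluing defines $F_J\to\cZ_J$. We compare levelwise realizations, pushing the cuts apart by amounts that increase strictly along the poset $[J]\times[q]$.

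By (M2), $|(F_J)_q|$ is the homotopy fiber product, over copies of $\cK_q$, of one space of $[1]\times[q]$-diagrams for each jump. This is the space of maps $[J]\times[q]\to\cK_\bullet$ that start at $\emptyset$. Hence $|F_J|\simeq\Zig_J$.

A point of $(\cZ_J)_q$ consists of such a diagram at each jump and a smooth path of chains over each interval. Before the first jump the chain is empty, by compactness. By Ehresmann's theorem and (M2), $|(\cZ_J)_q|$ is the same homotopy fiber product, and $F_J$ maps to the constant paths. These equivalences are compatible with enlarging $J$.
\end{proof}

Thus an inclusion of stepwise cuts gives a ladder, by taking its squares at the jumps and joining them along the paths of slices. Call the inclusion \emph{neutral} if every admissible functor to every good fibration inverts it.

An inclusion $A\subset A'$ is \emph{thick} if $A\subset\Int A'$. A \emph{collar} is an inclusion $\{\varphi\le r\}\subset\{\varphi\le r'\}$ of smooth cuts such that $[r,r']$ consists of regular values of $\varphi$ and $\varphi|_{\partial U}$. It is joined to an identity by a family, so it is invertible in the realization.

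\begin{lemma}\label{lem:thick}
Every stepwise cut $A$ is the source of arbitrarily small thick neutral inclusions.
\end{lemma}
\begin{proof}
Push the $i$-th wall outward within the slices by a small distance $\varepsilon_i>0$, where $\varepsilon_i$ increases strictly along the poset $[J]$. All jumps are now thick. Move each forward jump to a slightly earlier forward time and each backward jump to a slightly later backward time, prolonging the larger wall. The result $A'$ is stepwise and contains $A$ in its interior.

The inclusions of slices are collars, except on the short interval between a jump of $A$ and the corresponding jump of $A'$. Suppose the lifted rung is invertible before such an interval. On the interval, and hence just after it, the rung is cocartesian in the forward case and cartesian in the backward case. Just after the interval it lies over a collar, so it is invertible again. By induction the last rung is invertible.
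\end{proof}

A thick inclusion $A\subset B$, with $A$ stepwise and $B$ smooth, is a \emph{smoothing} if there is a vector field $\nu$ near its core with the following properties. It is tangent to $\partial U$. It points strictly outward along $\Fr B$ and along every wall of $A$. It has $dt(\nu)<0$ on the part of $\Fr A$ at a forward jump, and $dt(\nu)>0$ at a backward jump. Its trajectories sweep out the core from $\Fr A$ to $\Fr B$.

\begin{lemma}\label{lem:smooth}
Every stepwise cut $A$ has a smoothing. Every smoothing $A\subset B_1$ extends to a sequence of smoothings $A\subset\dots\subset B_2\subset B_1$ shrinking to $A$, in which each $B_{i+1}\subset B_i$ is a collar.
\end{lemma}
\begin{proof}
The conditions on $\nu$ along $\Fr A$ are convex. They can be met locally, because two walls that touch at a jump have the same outward conormal in the slice. So such a field exists. Near $\Fr A$ its trajectories form a compact manifold $Y$. A neighborhood of $\Fr A$ is an open subset of $Y\times\R$, in which $A$ is the subgraph of a continuous function. Take for the $B_i$ the subgraphs of smooth functions that decrease strictly to this one.
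\end{proof}

\subsection{Stepwise approximation of smooth cuts}
\begin{definition}
A \emph{shell} is an open subset $\Sigma\times(-\varepsilon,\varepsilon)$ of a timed manifold, with $\Sigma$ compact and with second coordinate $\varphi$. It comes with disjoint compact sets $F_\pm\subset\Sigma\setminus\partial\Sigma$. Put $\Sigma_0=\Sigma\setminus(F_+\cup F_-)$. We require:
\begin{enumerate}
\item $\partial_t\varphi<0$ over a neighborhood of $F_+$, and $\partial_t\varphi>0$ over a neighborhood of $F_-$;
\item over a neighborhood of $\overline{\Sigma_0}$, the function $t$ is independent of $\varphi$ and is a submersion on $\Sigma$.
\end{enumerate}
\end{definition}

Every smooth cut $\{\varphi\le0\}$ with compact frontier $\Sigma$ has a shell with coordinate $\varphi$. Indeed, at a critical point of $t|_\Sigma$ the form $d\varphi$ is a negative or a positive multiple of $dt$. Let $F_+$ and $F_-$ be small compact neighborhoods of these two disjoint closed sets. Then flow along a field $\nu$ with $d\varphi(\nu)=1$ that is tangent to the slices outside smaller neighborhoods. No genericity is needed.

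Fix a shell. We consider only cuts in it that lie between $\{\varphi\le-\varepsilon'\}$ and $\{\varphi\le\varepsilon'\}$ for some $\varepsilon'<\varepsilon$. Let $P_s$ be the poset of such smooth cuts of the slice at time $s$ that are subgraphs of smooth functions over $\Sigma_0$. An inclusion in $P_s$ is \emph{positive} if its two cuts agree over a neighborhood of $F_-$. It is \emph{negative} if they agree over a neighborhood of $F_+$.

Let $\mu\colon\Sigma\to[0,1]$ be smooth and equal to $0$ or to $1$ near each of $F_+$ and $F_-$. Interpolating graphs over $\Sigma_0$ defines $\mu a+(1-\mu)b\in P_s$ for all $a,b\in P_s$. An inclusion that is both positive and negative is joined to an identity by linear interpolation, so it is invertible in $\cK$.

A stepwise cut in the shell is \emph{adapted} if all its slices, including the one-sided ones, lie in the posets $P_s$, its forward jumps are positive, and its backward jumps are negative.

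\begin{lemma}\label{lem:exist}
For $-\varepsilon<r<r'<\varepsilon$ there is an adapted cut $A$ with thick inclusions $\{\varphi\le r\}\subset A\subset\{\varphi\le r'\}$.
\end{lemma}
\begin{proof}
Choose functions $\lambda_\pm\colon\Sigma\to[0,1]$ equal to $1$ near $F_\pm$. Their supports should be disjoint, should miss $\partial\Sigma$, and should lie where the sign conditions (1) hold. Let $\sigma_\pm(t)$ be nondecreasing step functions within $\delta$ of $t$, with finitely many jumps, all in $\mathbb T_\pm$. Let $\varphi_\pm(p)$ be the value of $\varphi$ at the point reached from $p$ by flowing along $\partial_t$ to time $\sigma_\pm(t(p))$. For small $\delta$, the function
\[\psi=\varphi+\lambda_+(\varphi_+-\varphi)+\lambda_-(\varphi_--\varphi)\]
is defined near $\{r\le\varphi\le r'\}$. It is uniformly close to $\varphi$. Over $\Sigma_0$ its derivative in the second coordinate is close to $1$.

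Over a neighborhood of $F_\pm$ and between jumps, $\psi$ is constant along $\partial_t$. There it is given by the restrictions of $\varphi$ to finitely many slices. By Sard's theorem these have a common regular value $\rho$ near $(r+r')/2$. Let $A$ be the closure of the set $\{\psi\le\rho\}$ taken over the non-jump times. Its walls are smooth, $t$ is a submersion on them, and its slices lie in the $P_s$. At a forward time $\psi$ decreases, and it changes only over the support of $\lambda_+$. At a backward time it increases, and it changes only over the support of $\lambda_-$. So $A$ is adapted.
\end{proof}

The next lemma is the only place where the Beck--Chevalley condition enters the proof of Theorem \ref{thm:dec}.

\begin{lemma}\label{lem:balanced}
Every inclusion $A\subset A'$ of cuts adapted to the same shell is neutral.
\end{lemma}
\begin{proof}
Fix a good fibration $E$ and $e\in E_\emptyset$. Fix also $\mu$ equal to $1$ near $F_+$ and to $0$ near $F_-$. An inclusion $a\subset a'$ in $P_s$ factors as a positive inclusion $a\subset c$ followed by a negative one $c\subset a'$, for instance with $c=\mu a'+(1-\mu)a$. An edge of $E$ over $a\subset a'$ then factors uniquely as a cocartesian edge, an edge in the fiber over $c$, and a cartesian edge. Call it \emph{balanced} if the middle edge is invertible. We establish three properties.

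(a) \emph{The notion does not depend on $c$.} Two choices $c,c'$ agree near $F_+\cup F_-$. Let $\kappa$ be $1$ near $F_+\cup F_-$ and supported where they agree. Then $c''=\kappa c+(1-\kappa)a'$ is a third choice, and it contains both. The inclusions $c\subset c''$ and $c'\subset c''$ are both positive and negative, so they are invertible in $\cK$.

(b) \emph{Composites of balanced edges are balanced.} It suffices to treat a cartesian edge over a negative inclusion $a\subset b$ followed by a cocartesian edge over a positive inclusion $b\subset d$. With $\lambda_\pm$ as in the previous proof, put
\[a_1=\lambda_-a+(1-\lambda_-)b,\qquad d_1=\lambda_+d+(1-\lambda_+)b.\]
The inclusions $a\subset a_1$ and $d_1\subset d$ are both positive and negative, so we may replace $a,d$ by $a_1,d_1$. The chain $a_1\subset b\subset d_1$ defines a distant square. Its fourth vertex $c$ has $a_1\subset c$ positive and $c\subset d_1$ negative. Now apply (BC).

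(c) \emph{If $u$ is cocartesian over a positive inclusion and $vu$ is balanced, then $v$ is balanced. If $v$ is cartesian over a negative inclusion and $vu$ is balanced, then $u$ is balanced.} In the first case, a positive--negative factorization under $v$ gives one under $vu$, with the same middle edge. So the claim follows from (a). The second case is dual.

Let $u_s$ be the rung of the lifted ladder over $A_s\subset A'_s$. We show that $u_s$ is balanced for all $s$. For very negative $s$ it is $\mathrm{id}_e$. Between jumps, the cut $\mu A'_s+(1-\mu)A_s$ varies smoothly with $s$. Hence the middle edge varies in a path, and it stays invertible.

At a forward time we have $u_{s+}\,j=j'\,u_{s-}$, where $j$ and $j'$ are cocartesian over positive inclusions. The right side is balanced by (b), so $u_{s+}$ is balanced by (c). At a backward time we have $j'\,u_{s+}=u_{s-}\,j$, where $j$ and $j'$ are cartesian over negative inclusions, and the same argument applies.

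Finally, $F_\pm$ miss the boundary. So the inclusion at time $0$ is both positive and negative, and $u_0$ is a balanced edge over equivalences. It is therefore invertible.
\end{proof}

A \emph{stepping} is a thick inclusion $\{\varphi\le r\}\subset A$ in a shell, with $A$ adapted. By Lemmas \ref{lem:exist} and \ref{lem:balanced}, every smooth cut $B$ has a stepping. Moreover, every stepping $B\subset A_1$ extends to a sequence of steppings $B\subset\dots\subset A_2\subset A_1$ shrinking to $B$, in which each $A_{i+1}\subset A_i$ is neutral.

These statements and Lemma \ref{lem:smooth} also hold for germs of families. Indeed, the vector fields and shells can be chosen in families, and the regular values and step functions chosen at the origin work for nearby parameters. We call a family of inclusions a smoothing or a stepping if such data exist locally on $S$.

\subsection{Proof of the stepwise decomposition theorem}
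\begin{lemma}\label{lem:loc}
Let $\cX\subset\cA$ be a full subcategory of an $\infty$-category, and let $w$ be a class of morphisms of $\cX$. Let $v$ be a class of morphisms from objects outside $\cX$ to objects of $\cX$. Assume that every $A\notin\cX$ is the source of a member of $v$. Assume also that every member $A\to X_1$ of $v$ extends to a tower $A\to\dots\to X_2\to X_1$ that is coinitial in $\cX_{A/}$ and has all $X_{i+1}\to X_i$ in $w$. Then $\cX[w^{-1}]\to\cA[(w\cup v)^{-1}]$ is an equivalence.
\end{lemma}
\begin{proof}
A functor on $\cX$ that inverts $w$ is constant on these towers. So it has a right Kan extension to $\cA$, and an extension is the right Kan extension exactly when it inverts $v$. The claim follows from \cite[4.3.2.15]{HTT}.
\end{proof}

Let $\cA(S)$ have as objects the disjoint union of the objects of $\cJ(S)$ and $\cZ(S)$. Morphisms between objects of the same kind are as before. Morphisms between objects of different kinds are the thick inclusions. A composite with a thick inclusion is thick, so this is a category. It maps to $\cK(S)$.

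In a stalk of $\cA$, a sequence of thick inclusions shrinking to a cut $A$ is coinitial among the thick inclusions out of $A$. Indeed, any thick inclusion factors through all late terms of the sequence. Any two factorizations are embeddings that agree near $\Fr A$, so they agree on a later term. Hence Lemma \ref{lem:loc} applies twice in each stalk, once to $\cJ$ and once to $\cZ$. Localization commutes with colimits, so Lemma \ref{lem:stalk}, Proposition \ref{prop:phillips} and Lemma \ref{lem:zig} give
\begin{align}
\cO&\simeq\cA[\text{collars},\text{smoothings}]^{-1},\label{eq:one}\\
\Zig[\text{neutral}]^{-1}&\simeq\cA[\text{neutral},\text{steppings}]^{-1}.\label{eq:two}
\end{align}
Here the brackets list the inclusions that are inverted. Both equivalences lie over $\cK$, because all four classes restrict on $\partial U$ to equivalences. (For the neutral class, use the good fibration $E=\cK$.) Let $\tau\colon\cA\to\cO$ be the localization \eqref{eq:one}.

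\begin{proof}[Proof of Theorem \ref{thm:dec}]
\emph{Step 1: $\tau$ sends forward truncation morphisms to cocartesian edges, and backward ones to cartesian edges.} By Lemma \ref{lem:zig}, a truncation morphism is represented by an inclusion of stepwise cuts with product walls. Its core is the common frontier before the last jump time $s$, together with a block $T\times[s,0]$. Here $T$ is the last jump. Its image under $\tau$ is the region $W$ between nested smoothings, with frontiers $Y$ and $Y'$.

If $s$ is forward, choose an outward field with $dt<0$ on the block. Its flow shows that $W$ is a collar from $Y\cup T$ to $Y'$. If $s$ is backward, choose one with $dt>0$ on the block. Then $W$ is a collar from $Y$ to $T\cup Y'$. Apply Lemma \ref{lem:O}.

The same argument shows that $\cO$ has all cartesian lifts. It is a good fibration by Lemma \ref{lem:good} below, whose proof is independent of this section. Hence $\tau|_{\Zig}$ is admissible, and $\tau$ inverts neutral inclusions.

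\emph{Step 2: a functor on $\cA$ that inverts neutral inclusions inverts the steppings if and only if it inverts the collars and the smoothings.} Suppose it inverts collars, and let $B\subset A_1$ be a stepping. Choose a collar $B\subset B_1$ and an adapted cut $A_2$, with thick inclusions $B\subset A_2\subset B_1\subset A_1$. Both $B\subset B_1$ and $A_2\subset A_1$ are inverted. By the two-out-of-six property, so is $B\subset A_1$.

Conversely, suppose it inverts steppings. By compactness a collar is a composite of collars $B\subset B'$ that lie in shells. For a stepping $B'\subset A$ in the same shell, $B\subset A$ is a stepping too. So collars are inverted. Let $A\subset B_1$ be a smoothing. Lemmas \ref{lem:thick} and \ref{lem:smooth} give thick inclusions $A\subset B_2\subset A'\subset B_1$, with $A\subset A'$ neutral and $B_2\subset B_1$ a collar. Apply two-out-of-six again.

\emph{Step 3: conclusion.} By Steps 1 and 2, $\tau$ inverts all four classes. By \eqref{eq:one}, \eqref{eq:two} and Step 2, its restriction therefore induces an equivalence
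\begin{equation}\label{eq:three}
\Zig[\text{neutral}]^{-1}\simeq\cO
\end{equation}
over $\cK$. In particular every object of $\cO$ is equivalent to some $\tau(z)$. Any morphism of $\cK$ out of or into the last vertex of $z$ can be appended to $z$. So by Step 1, the cocartesian and cartesian edges of $\cO$ are, up to equivalence, exactly the images of the forward and backward truncation morphisms.

Hence a functor $G\colon\cO\to E$ over $\cK$ preserves both kinds of edges if and only if $G\tau$ is admissible. Admissible functors invert neutral inclusions by definition. So \eqref{eq:three} identifies $\Map^{\mathrm{bi}}_\cK(\cO,E)$ with the space of admissible functors, and Lemma \ref{lem:adm} finishes the proof.
\end{proof}

\section{The Classification of Extended Theories with a Vector Field}\label{sec:class}

\begin{lemma}\label{lem:good}
Let $\cC$ be a symmetric monoidal $(\infty,n)$-category with duals, and let $Z\colon\Bord_{n-1}^\theta\to\cC$ be symmetric monoidal. Then $\Omega^{n-2}Z\colon\cK\to\Omega^{n-2}\cC$ is good. In particular $\iota\colon\cK\to\cD$ is good, and $\cO$ is a good fibration.
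\end{lemma}
\begin{proof}
The right adjoints exist because $\cC$ has duals. Let $a\subset b\subset d$ define a distant square. Choose a hypersurface that separates the closures of $b\setminus a$ and $d\setminus b$ and is transverse to $\Fr b$. It meets the core only where all four cuts coincide, in a closed $(n-3)$-manifold $Q$.

Suppose $n\ge3$. The square is then the image of a product of two morphisms under the composition functor
\[\Hom(Q,\emptyset)\times\Hom(\emptyset,Q)\longrightarrow\cK\]
of $\Omega^{n-3}\Bord_{n-1}^\theta$. So its image under $Z$ is the image of a product of two $1$-morphisms under a composition $2$-functor of $\Omega^{n-3}\cC$. Both $1$-morphisms have right adjoints. The mate of a product square is invertible, and $2$-functors preserve mates.

If $n\le2$, then $Q$ is empty, and we use the tensor product in place of composition. The last assertions follow from (M4) and Lemma \ref{lem:O}.
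\end{proof}

\begin{theorem}\label{thm:once}
For every symmetric monoidal $(\infty,2)$-category $\cT$, restriction identifies $\Map^\otimes(\cD,\cT)$ with the union of those components of $\Map^\otimes(\cK,\cT)$ that consist of good functors.
\end{theorem}
\begin{proof}
Squares with two parallel identities are distant, and a disjoint union of distant squares is distant. So Lemma \ref{lem:plus} provides a universal good symmetric monoidal functor $\cK\to\cK^+$. By Lemma \ref{lem:good}, $\iota$ extends to a symmetric monoidal functor $\cK^+\to\cD$. We show that this is an equivalence.

Up to homotopy, a $(\theta\oplus1)$-structure comes from a $\theta$-structure exactly when its last vector can be deformed into the last normal direction. The two vectors are sections of an $S^{n-1}$-bundle. So this is always possible over a manifold of dimension at most $n-2$. Hence the functor is essentially surjective.

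The functor $\Hom_{\cK^+}(\emptyset,-)$ on $\cK$ classifies the free good fibration on an object over $\emptyset$, by Lemma \ref{lem:plus}. The same holds for $\Hom_\cD(\emptyset,\iota-)$, by Lemma \ref{lem:O} and Theorem \ref{thm:dec}. The map between them commutes with right adjoints and preserves the generators, so it is an equivalence. Every object of $\cK^+$ comes from $\cK$ and is therefore dualizable. Hence $\Hom(N,N')\simeq\Hom(\emptyset,N^\vee\otimes N')$ on both sides, and the functor is fully faithful.
\end{proof}

\begin{theorem}\label{thm:step}
Let $\cC$ be a symmetric monoidal $(\infty,n)$-category with duals. Then restriction along $\iota$ is an equivalence
\[\Map^\otimes(\Bord_n^{\theta\oplus1},\cC)\simeq\Map^\otimes(\Bord_{n-1}^\theta,\cC).\]
\end{theorem}
\begin{proof}
By Theorem \ref{thm:once} and Lemma \ref{lem:good}, the map
\[\Map^\otimes(\cD,\Omega^{n-2}\cC)\to\Map^\otimes(\cK,\Omega^{n-2}\cC)\]
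is an inclusion of components, and its image contains $\Omega^{n-2}Z$ for every $Z\colon\Bord_{n-1}^\theta\to\cC$. For $n=1$ this is the claim, because delooping is fully faithful.

For $n\ge2$, apply Lemma \ref{lem:unfold} to $\iota$ with $r=n-2$. Its first hypothesis holds by (M4). For the second, consider a $j$-morphism with $j\le n-2$ whose boundary comes from $\Bord^\theta_{n-1}$. Two sections of an $S^{n-1}$-bundle over it that agree on the boundary are homotopic relative to the boundary. So the morphism is equivalent to one that comes from $\Bord^\theta_{n-1}$. The lemma now shows that our map is a base change of the displayed one, along a map that lands in its image.
\end{proof}

\section{Extended HFTs and Their Classification}

It remains to remove the vector field. We do this by descent along the sphere bundle.

\begin{lemma}\label{lem:descent}
Let $\theta=(B,V)$ have rank $n\ge1$. Let $B_\bullet$ be the \v Cech nerve of the sphere bundle of $V$ over $B$, and let $\theta_\bullet$ be the pulled back structures. Then $\Bord_n^\theta$ is the colimit of the $\Bord_n^{\theta_\bullet}$ in symmetric monoidal $(\infty,n)$-categories.
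\end{lemma}
\begin{proof}
A lift of a $\theta$-structure on $U$ to a $\theta_0$-structure is a unit vector field on $U$. By (M1), the spaces of $\theta_\bullet$-cells of a given degree form the \v Cech nerve of the map from $\theta_0$-cells to $\theta$-cells. Its colimit is the image of that map. This image is the union of the components of those cells that have a nowhere zero vector field near the core.

A short cell has such a field, since a neighborhood of its core has no closed component. The condition depends only on the core. So, when all indices but the last are fixed, the inclusion of the image is a categorical equivalence by Lemma \ref{lem:short}. Hence this inclusion becomes an equivalence on passing to symmetric monoidal $(\infty,n)$-categories. That passage is a localization, so it preserves colimits.
\end{proof}

\begin{theorem}\label{thm:CH}
Let $\cC$ be a symmetric monoidal $(\infty,n)$-category with duals.
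\begin{enumerate}
\item Evaluation at the point is an equivalence $\Map^\otimes(\Bord_n^{\fr},\cC)\simeq\cC^\simeq$.
\item If $\theta=(B,V)$ has rank $n$ and orthonormal frame bundle $P$, then $\Map^\otimes(\Bord_n^\theta,\cC)\simeq\Map_{O(n)}(P,\cC^\simeq)$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $n=0$, the category $\Bord_0^\theta$ is the free symmetric monoidal $\infty$-groupoid on $B$, and both parts hold. Let $n\ge1$. Functors from $\Bord_{n-1}^\theta$ to $\cC$ land in the underlying $(\infty,n-1)$-category of $\cC$, which has duals. So part (1) follows from Theorem \ref{thm:step} by induction.

For $b\in B$, let $\theta_b$ be the structure $(\{b\},V_b)$. By part (1), we must show that the natural map
\begin{equation}\label{eq:lim}
\Map^\otimes(\Bord_n^\theta,\cC)\longrightarrow\lim_{b\in B}\Map^\otimes(\Bord_n^{\theta_b},\cC)
\end{equation}
is an equivalence, because its target is $\Map_{O(n)}(P,\cC^\simeq)$. Suppose first that $\theta=\theta'\oplus1$. The restriction map of Theorem \ref{thm:step} is natural in $\theta'$. It identifies \eqref{eq:lim} with the corresponding map for $\theta'$, which is an equivalence by induction.

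In general, each $\theta_j$ of Lemma \ref{lem:descent} splits off a trivial line, so \eqref{eq:lim} is an equivalence for it. The source of \eqref{eq:lim} is the limit of the sources for $\theta_\bullet$, by Lemma \ref{lem:descent}. Its target is the limit of the targets, because $B$ is the colimit of $B_\bullet$. This completes the proof.
\end{proof}

\begin{cor}\label{cor:HFT}
Let $X$ be a CW-complex and let $H$ be $SO(n)$ or $O(n)$. The space of fully extended $n$-dimensional HFTs with structure group $H$, target $X$ and values in $\cC$ is $\Map(X,(\cC^\simeq)^{hH})$.
\end{cor}
\begin{proof}
Take $B=X\times BH$, with the bundle pulled back from $BH$.
\end{proof}

Nothing is lost by working with mapping spaces, since symmetric monoidal transformations between field theories are invertible \cite[\S2.4]{Lu}. A target without duals may be replaced by its subcategory of fully dualizable objects, by (M4).

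\appendix
\section{Adjoining Adjoints and Unfolding}

\subsection{Adjoining adjoints}
Consider $\infty$-categories $\cK$ with a set of \emph{marked} commutative squares that contains all squares with two parallel identities. A functor to an $(\infty,2)$-category is \emph{good} if it sends all morphisms to left adjoints, and the mate of each marked square with respect to its horizontal arrows is invertible.

We use two known results. First, the space of coherent adjunctions extending a given left adjoint is contractible \cite{RV}. Second, a morphism of $\Fun(\cX,\cT)$ is a left adjoint if and only if its components are left adjoints and its naturality squares have invertible mates \cite[Theorem 4.6]{Hau}.

\begin{lemma}\label{lem:plus}
There is an essentially surjective functor $\cK\to\cK^+$ such that $\Map(\cK^+,\cT)$ is the union of the components of good functors in $\Map(\cK,\cT)$. Moreover:
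\begin{enumerate}
\item The functor $\Hom_{\cK^+}(x,-)$ classifies the free good fibration on an object over $x$.
\item Suppose $\cK$ is symmetric monoidal and tensor products of marked squares are marked. Then $\cK^+$ is symmetric monoidal and has the same universal property for symmetric monoidal functors.
\end{enumerate}
\end{lemma}
\begin{proof}
Attach a copy of the free adjunction along each morphism, and invert the mates of the marked squares. By \cite{RV} the result has the stated property. Its $1$-morphisms are generated by the morphisms $g$ of $\cK$ and their right adjoints $g^R$.

(1) Apply the universal property with $\cT=\Cat_\infty$ and with $\cT=\Fun([1],\Cat_\infty)$. It shows that functors $\cK^+\to\Cat_\infty$ are the good functors on $\cK$. It also shows that transformations between them are the transformations on $\cK$ that commute with right adjoints. On fibrations, these are the functors that preserve cocartesian and cartesian edges. Now use the enriched Yoneda lemma \cite{Hi}.

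(2) The construction $(-)^+$ is left adjoint to the functor that sends $\cT$ to its category of left adjoints, with the squares having invertible mate marked. So it suffices to show that $(-)^+$ preserves finite products. The adjunction then lifts to commutative monoids.

By currying twice, a functor $\cK_1^+\times\cK_2^+\to\cT$ is a functor $\cK_1\times\cK_2\to\cT$ with three properties. It is good in each variable. The product square of $f\in\cK_1$ and $g\in\cK_2$ has an invertible mate in each direction. The resulting square of $f$ and $g^R$ has an invertible mate with respect to $f$. The third property is automatic, because that mate is the isomorphism between the two composites of $f^R$ and $g^R$.

Product squares are marked in $\cK_1\times\cK_2$. Conversely, every pair of marked squares is a pasting of two product squares and a marked square in each variable. So the first two properties say exactly that the functor is good.
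\end{proof}

\subsection{Unfolding}
\begin{lemma}\label{lem:unfold}
Let $r\ge0$, and let $\iota\colon\cB\to\cB'$ be a symmetric monoidal functor of $(\infty,r+2)$-categories. Assume the following.
\begin{enumerate}
\item The objects of $\cB$ are dualizable, and its $j$-morphisms have right adjoints for $1\le j\le r$.
\item The functor $\iota$ is essentially surjective on objects. For $1\le j\le r$, it is essentially surjective on $j$-morphisms between the images of any two parallel $(j-1)$-morphisms.
\end{enumerate}
Then for every symmetric monoidal $(\infty,r+2)$-category $\cC$,
\[\Map^\otimes(\cB',\cC)\simeq\Map^\otimes(\cB,\cC)\times_{\Map^\otimes(\Omega^r\cB,\Omega^r\cC)}\Map^\otimes(\Omega^r\cB',\Omega^r\cC).\]
\end{lemma}
\begin{proof}
The case $r=0$ is trivial, so let $r\ge1$. Put $\mathcal G=\Omega^r\cB$ and $\mathcal H=\Omega^r\cB'$. Delooping is left adjoint to $\Omega$ \cite[\S6.3]{GH}. So the right side is corepresented by the pushout
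\[\cP=\cB\otimes_{\mathrm B^r\mathcal G}\mathrm B^r\mathcal H,\]
which is the realization of the bar construction $\cB\times(\mathrm B^r\mathcal G)^\bullet\times\mathrm B^r\mathcal H$. We must show that $\cP\to\cB'$ is an equivalence.

Before completion, the deloopings have one object, so the bar construction has a constant space of objects. Sifted colimits of enriched categories with a fixed space of objects are computed on morphism objects. Completion preserves colimits, finite products and morphism objects \cite[\S5 and Appendix A]{GH}. Hence $\cB\to\cP$ is essentially surjective, and
\[\Hom_\cP(x,y)\simeq\Hom_\cB(x,y)\otimes_{\mathrm B^{r-1}\mathcal G}\mathrm B^{r-1}\mathcal H.\]
Iterating, all $j$-morphisms of $\cP$ with $j<r$ come from $\cB$. For parallel $(r-1)$-morphisms $f,g$ we get $\Hom_\cP(f,g)\simeq\Hom_\cB(f,g)\otimes_{\mathcal G}\mathcal H$. In particular $\Omega^r\cP\simeq\mathcal H$. By (2), $\mathcal G\to\mathcal H$ is essentially surjective, so the $r$-morphisms of $\cP$ also come from $\cB$.

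Thus $\cP\to\cB'$ satisfies (1) and (2), and it is an equivalence on $\Omega^r$. We show by induction on $r$ that any such functor is an equivalence. The inductive hypothesis applies to $\Omega\cP\to\Omega\cB'$, so that functor is an equivalence. By (1), there are equivalences
\[\Hom(x,y)\simeq\Hom(1,x^\vee\otimes y),\qquad\Hom(f,g)\simeq\Hom_{\Omega\cP}(1,f^Rg)\quad\text{for }f,g\colon1\to z,\]
and symmetric monoidal functors respect them. Hence the functor is fully faithful on each $\Hom(x,y)$. By (2) it is essentially surjective on objects and on $1$-morphisms, so it is an equivalence.
\end{proof}

\end{document}
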